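\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\title[A constellation that needs a measurable cardinal]{A constellation of cardinal characteristics\\ that needs a measurable cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\afrak}{\mathfrak a}
\newcommand{\bfrak}{\mathfrak b}
\newcommand{\dfrak}{\mathfrak d}
\newcommand{\hfrak}{\mathfrak h}
\newcommand{\ifrak}{\mathfrak i}
\newcommand{\mfrak}{\mathfrak m}
\newcommand{\pfrak}{\mathfrak p}
\newcommand{\sfrak}{\mathfrak s}
\newcommand{\CD}{\textnormal{CD}}
\newcommand{\Hech}{\mathbb D}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
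\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{notation*}{Notation}

\begin{document}

\begin{abstract}
We show that $\pfrak=\dfrak<\afrak$ is equiconsistent with the existence of a measurable cardinal. So large cardinals cannot be removed from all consistency results on the order of the classical cardinal characteristics.

This follows from a ZFC theorem: if $\pfrak=\dfrak=\kappa$, then $\afrak=\kappa$ if and only if the product space $\omega^\kappa$ has a closed discrete subset of size $\kappa$. In particular, $\pfrak=\dfrak=\aleph_n$ implies $\afrak=\aleph_n$. The case $n=1$ is the recent solution of Roitman's problem.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about a limit to the program of realizing constellations of cardinal characteristics by forcing over a model of ZFC alone. Several constellations were first obtained from large cardinals, and the large cardinals were removed later. This happened for $\dfrak<\afrak$~\cite{Sh}, for $\aleph_1<\sfrak<\bfrak<\afrak$~\cite{Me,FM}, and for Cicho\'n's maximum~\cite{GKS,GKMS2}. Goldstern, Kellner, Mej\'ia and Shelah~\cite{GKMS} then added $\mfrak$, $\pfrak$ and $\hfrak$ to Cicho\'n's maximum. They obtained thirteen different values, which can be prescribed almost freely, over any model of GCH.

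These results suggest two expectations: that a consistent constellation of the classical characteristics can always be forced without large cardinals, and that it can be realized with small values such as $\aleph_1,\dots,\aleph_n$. We refute the first and, granting the consistency of a measurable cardinal, the second. The counterexample uses only the following characteristics.

\begin{definition}
\begin{enumerate}[(1)]
\item A \emph{pseudo-intersection} of a family $\mathcal F$ of subsets of $\omega$ is an infinite set that is almost contained in each member of $\mathcal F$. The number $\pfrak$ is the least size of a family that has no pseudo-intersection, although each finite subfamily has an infinite intersection.
\item The numbers $\bfrak$ and $\dfrak$ are the least sizes of an unbounded and of a cofinal subset of $(\omega^\omega,\le^*)$, respectively.
\item A \emph{mad family} is an infinite family of infinite subsets of $\omega$, any two of which have a finite intersection, that is maximal with this property. The number $\afrak$ is the least size of a mad family.
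\end{enumerate}
\end{definition}

ZFC proves that $\pfrak$ and $\bfrak$ are regular and that
\[
\aleph_1\le\pfrak\le\bfrak\le\dfrak,\qquad \bfrak\le\afrak;
\]
see~\cite{Blass}. Shelah~\cite{Sh} forced $\dfrak=\aleph_2<\afrak$ without large cardinals. Recently, Pelayo-G\'omez~\cite{PG} solved Roitman's problem by showing that $\dfrak=\aleph_1$ implies $\afrak=\aleph_1$. Note that $\dfrak=\aleph_1$ is the smallest instance of $\pfrak=\dfrak$. We determine, in every instance, whether $\afrak=\dfrak$:
\begin{center}
\emph{If $\pfrak=\dfrak=\kappa$, then $\afrak=\kappa$ iff $\omega^\kappa$ has a closed discrete subset of size $\kappa$.}
\end{center}
When $\pfrak=\dfrak=\kappa$, the failure of the right hand side turns out to be a large cardinal property. This gives the main result, Theorem~\ref{thm:main}:
\begin{center}
\emph{$\pfrak=\dfrak<\afrak$ is equiconsistent with a measurable cardinal,\\ and it implies that there is a weakly inaccessible cardinal below $\dfrak$.}
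\end{center}
For example, $\mathrm{MA}_{\aleph_1}$ together with $\dfrak=\aleph_2$ implies $\afrak=\aleph_2$, and no forcing extension of $L$ satisfies $\pfrak=\dfrak<\afrak$.

The sections are organized as follows.
\smallskip

\noindent\textbf{S.~\ref{sec:prelim}: Preliminaries.} We collect facts about $\pfrak$ and $\dfrak$, introduce the property $\CD$ (for ``closed discrete''), and explain which ideas come from earlier work.
\smallskip

\noindent\textbf{S.~\ref{sec:small}: Small almost disjoint families.} Given an almost disjoint family $B$ of size ${<}\kappa$, we find $\kappa$ many sets almost disjoint from $B$ that catch every infinite set almost disjoint from $B$. This is where $\CD$ is used.
\smallskip

\noindent\textbf{S.~\ref{sec:a}: $\afrak$.} We construct a mad family of size $\kappa$ and prove the ZFC theorem.
\smallskip

\noindent\textbf{S.~\ref{sec:lower}: The failure of $\CD$.} We derive a weakly inaccessible cardinal and an inner model with a measurable cardinal.
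\smallskip

\noindent\textbf{S.~\ref{sec:upper}: Ultrapowers.} We force $\pfrak=\dfrak<\afrak$ from a measurable cardinal, which completes the main theorem.
\smallskip

\noindent\textbf{S.~\ref{sec:ext}: Extensions.} We give an application to the independence number and list what remains open.

\begin{notation*}
``Almost all'' means ``all but finitely many''. For $x,y\subseteq\omega$ we write $x\perp y$ if $x\cap y$ is finite. For a family $B$ of subsets of $\omega$, let $B^\perp$ be the set of all $y\subseteq\omega$ with $y\perp b$ for every $b\in B$. Finite sets are allowed here. The space $\omega^\kappa$ is the product of $\kappa$ copies of the discrete space $\omega$, and $\dist$ is the usual metric on $2^\omega$.
\end{notation*}

\section{Preliminaries}\label{sec:prelim}

\subsection{The numbers \texorpdfstring{$\pfrak$ and $\dfrak$}{p and d}}

\begin{fact}\label{fact:basic}
\begin{enumerate}[(a)]
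\item If $S\subseteq2^\omega$ and $|S|<\pfrak$, then every subset of $S$ has the form $S\cap F$ for an $F_\sigma$ set $F$.
\item Every $G_\delta$ subset of $2^\omega$ is the union of at most $\dfrak$ compact sets.
\end{enumerate}
\end{fact}

Item (a) is almost disjoint coding~\cite{MS}, combined with Bell's theorem~\cite{Bell}. Item (b) holds because a nonempty Polish space is a continuous image of $\omega^\omega$.

Suppose that $\pfrak=\dfrak=\kappa$. Then $\bfrak=\kappa$ as well, so we can fix a \emph{scale} $(f_\alpha)_{\alpha<\kappa}$. This is a sequence of strictly increasing functions with $f_\alpha(n)>n$, such that each $f\in\omega^\omega$ satisfies $f\le^*f_\alpha$ for all sufficiently large $\alpha$. Put $i^\alpha_0=0$, $i^\alpha_{j+1}=f_\alpha(i^\alpha_j)$ and
\[
I^\alpha_j=[i^\alpha_j,i^\alpha_{j+1}).
\]
By considering the function $n\mapsto\min(y\setminus n)+1$ we get:

\begin{fact}\label{fact:scale}
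Let $y\subseteq\omega$ be infinite. For all sufficiently large $\alpha<\kappa$, the set $y$ meets $I^\alpha_j$ for almost all $j$.
\end{fact}

\subsection{Closed discrete sets}

\begin{definition}
For cardinals $\lambda$ and $\kappa$, with $\kappa$ infinite, $\CD(\lambda,\kappa)$ says that $\omega^\kappa$ has a closed discrete subset of size $\lambda$.
\end{definition}

A set is closed and discrete iff it has no accumulation point, that is, iff each point of the space has a neighborhood containing only finitely many of its elements. The property $\CD(\lambda,\kappa)$ is preserved when $\lambda$ decreases or $\kappa$ increases, and $\CD(\aleph_0,\kappa)$ always holds.

Given an ultrafilter $U$ on $\lambda$, call a function on $\lambda$ \emph{$U$-constant} if it is constant on a set in $U$.

\begin{lemma}\label{lem:cd}
Let $\lambda\le\kappa$.
\begin{enumerate}[(a)]
\item If $\CD(\lambda,\kappa)$ holds, then there are functions $h_\zeta:\lambda\to\omega$ $(\zeta<\kappa)$ with the following property. For every $z\in\omega^\kappa$ there is a finite $u\subseteq\kappa$ such that $\{\gamma<\lambda:(\forall\zeta\in u)\ h_\zeta(\gamma)=z(\zeta)\}$ is finite.
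\item If $\CD(\lambda,\kappa)$ fails, then for every family $\mathcal H$ of at most $\kappa$ functions from $\lambda$ to $\omega$ there is a nonprincipal ultrafilter $U$ on $\lambda$ such that every $h\in\mathcal H$ is $U$-constant.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), enumerate a closed discrete set injectively as $(z_\gamma)_{\gamma<\lambda}$ and put $h_\zeta(\gamma)=z_\gamma(\zeta)$.

For (b), we may assume that $\mathcal H$ contains the characteristic functions of all singletons. Then the points $(h(\gamma))_{h\in\mathcal H}$ of $\omega^{\mathcal H}$, for $\gamma<\lambda$, are distinct. So they have an accumulation point $z$. Any finitely many of the sets $\{\gamma:h(\gamma)=z(h)\}$ have an infinite intersection. Let $U$ be a nonprincipal ultrafilter containing all of them.
\end{proof}

The next lemma is a topological form of the averaging argument with which Shelah~\cite{Sh} destroys mad families.

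\begin{lemma}\label{lem:madcd}
$\CD(\afrak,\afrak)$ holds.
\end{lemma}

\begin{proof}
Let $A$ be a mad family of size $\afrak$. For $a\in A$ define a point $z_a\in\omega^{\omega\cup A}$ as follows. For $n\in\omega$, let $z_a(n)$ be the $n$-th element of $a$. For $c\in A\setminus\{a\}$, let $z_a(c)$ be the least $k$ with $a\cap c\subseteq k$. Put $z_a(a)=0$. These points are distinct.

Suppose that they have an accumulation point $z$. Then $z{\restriction}\omega$ is strictly increasing, so $b=\{z(n):n\in\omega\}$ is infinite. Let $c\in A$, and suppose that $z(n)\in c$. There is $a\ne c$ in $A$ such that $z_a$ agrees with $z$ at $n$ and at $c$. Then $z(n)\in a\cap c$, and therefore $z(n)<z(c)$. Thus $b\perp c$ for all $c\in A$, contradicting maximality.
\end{proof}

\subsection{History}\label{subsec:history}

Shelah~\cite{Sh} gave two proofs of the consistency of $\dfrak<\afrak$. One iterates ultrapowers of a ccc poset by a measure. The other replaces the measure by a template and an isomorphism of names argument. Brendle~\cite{Br} gives an account of both. Mej\'ia~\cite{Me} and Fischer and Mej\'ia~\cite{FM} extended them to obtain $\aleph_1<\sfrak<\bfrak<\afrak$. Section~\ref{sec:upper} uses Shelah's first method, with additional $\sigma$-centered iterands. We include the proof because we need $\pfrak=\dfrak$.

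From Pelayo-G\'omez~\cite{PG} we take the idea of handling pairs of indices of a scale one at a time, while maintaining decreasing sets of reserved intervals. Closing off at an ordinal of countable cofinality also appears in his construction of an almost strongly separable family. His proof needs the family built so far to be countable. For then the finite intersections of a set with its members are described by a function in $\omega^\omega$, and this function can be dominated. What is new here is a replacement for this step at uncountable stages: Section~\ref{sec:small}, and the sets $E^\alpha_\beta$ of Section~\ref{sec:a}.

Closed discrete subsets of $\omega^\kappa$ were studied by Mycielski~\cite{My}, who proved $\CD(\lambda,\lambda)$ below the first weakly inaccessible cardinal. Lemma~\ref{lem:ulam} is a form of this result, proved by Ulam's matrix argument.

\section{Almost disjoint families of size less than \texorpdfstring{$\pfrak$}{p}}\label{sec:small}

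Two almost disjoint subfamilies of size $\aleph_1$ need not be separated by a single set, even if $\pfrak$ is large: they may form a Luzin gap. This obstruction disappears if we look only at infinitely many intervals of a given partition.

\begin{lemma}\label{lem:local}
Let $(I_j)_{j<\omega}$ be a partition of $\omega$ into consecutive finite intervals.
\begin{enumerate}[(a)]
\item For $n<\omega$, let $\mathcal B_n$ and $\mathcal G_n\subseteq\mathcal B_n^\perp$ be families of fewer than $\pfrak$ subsets of $\omega$. Then there are an infinite $N\subseteq\omega$ and sets $H_n\subseteq\omega$ such that for every $n$:
\begin{itemize}
\item if $b\in\mathcal B_n$, then $b\cap I_j\cap H_n=\emptyset$ for almost all $j\in N$;
\item if $G\in\mathcal G_n$, then $G\cap I_j\subseteq H_n$ for almost all $j\in N$.
\end{itemize}
\item Let $\lambda<\pfrak$, let $a_\gamma\subseteq\omega$ $(\gamma<\lambda)$ be pairwise almost disjoint, and let $x_\gamma\in2^\omega$. Then there are an infinite $N\subseteq\omega$ and a map $\varphi:\bigcup_{j\in N}I_j\to2^\omega$ with the following property. For all $\gamma<\lambda$ and $\varepsilon>0$, almost all $m\in a_\gamma\cap\dom\varphi$ satisfy $\dist(\varphi(m),x_\gamma)<\varepsilon$.
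\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Omega$ be the countable set of all pairs $(j,(K_n)_{n\le j})$ with $K_n\subseteq I_j$. Consider the following subsets of $\Omega$:
\begin{itemize}
\item for $n<\omega$ and $b\in\mathcal B_n$, the set of pairs with $n\le j$ and $b\cap K_n=\emptyset$;
\item for $n<\omega$ and $G\in\mathcal G_n$, the set of pairs with $n\le j$ and $G\cap I_j\subseteq K_n$.
\end{itemize}
Any finitely many of these sets have a common element with first coordinate $j$, for every large enough $j$. Indeed, let $K_n$ be the intersection of $I_j$ with the union of those $G$ that were given with index $n$.

There are fewer than $\pfrak$ such sets, so they have a pseudo-intersection. Each $j$ is the first coordinate of only finitely many elements of $\Omega$. So we may thin out the pseudo-intersection until its first coordinates are distinct. Let $N$ be the set of these coordinates, and let $H_n$ be the union of the corresponding sets $K_n$.

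(b) Now let $\Omega$ consist of all pairs $(j,\psi)$ with $\psi:I_j\to2^j$. To $\gamma<\lambda$ associate the set of pairs such that $\psi(m)=x_\gamma{\restriction}j$ for all $m\in a_\gamma\cap I_j$. For finitely many $\gamma$, the sets $a_\gamma\cap I_j$ are pairwise disjoint once $j$ is large. So we again get a pseudo-intersection whose first coordinates are distinct and form a set $N$. If $(j,\psi)$ belongs to it and $m\in I_j$, let $\varphi(m)$ be $\psi(m)$ followed by zeros.
\end{proof}

Next we move $\CD$ from $\omega^\kappa$ to the reals.

\begin{lemma}\label{lem:cover}
Assume $\lambda<\pfrak$, $\dfrak\le\kappa$ and $\CD(\lambda,\kappa)$. Let $S\subseteq2^\omega$ have size $\lambda$. Then $2^\omega$ is the union of at most $\kappa$ closed sets, each of which has a finite intersection with $S$.
\end{lemma}

\begin{proof}
Enumerate $S$ injectively as $(x_\gamma)_{\gamma<\lambda}$, and take $(h_\zeta)_{\zeta<\kappa}$ from Lemma~\ref{lem:cd}(a). Fix $\zeta$, and apply Fact~\ref{fact:basic}(a) to each of the sets $\{x_\gamma:h_\zeta(\gamma)=n\}$. This gives closed sets $C_{\zeta,k}$ $(k<\omega)$ that cover $S$, and numbers $v(\zeta,k)$, such that
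\[
x_\gamma\in C_{\zeta,k}\quad\text{implies}\quad h_\zeta(\gamma)=v(\zeta,k).
\]
Our family consists of:
\begin{enumerate}[(i)]
\item for each $\zeta$, at most $\dfrak$ compact sets whose union is $2^\omega\setminus\bigcup_kC_{\zeta,k}$;
\item all finite intersections of sets $C_{\zeta,k}$ that contain only finitely many points of~$S$.
\end{enumerate}
The sets in (i) exist by Fact~\ref{fact:basic}(b), and they are disjoint from $S$.

Suppose that $x\in2^\omega$ lies in no set from (i). For each $\zeta$ choose $k_\zeta$ with $x\in C_{\zeta,k_\zeta}$, and put $z(\zeta)=v(\zeta,k_\zeta)$. Take the finite set $u$ given for $z$ by Lemma~\ref{lem:cd}(a). Then $\bigcap_{\zeta\in u}C_{\zeta,k_\zeta}$ contains $x$ and is listed in (ii).
\end{proof}

The two lemmas together give the tool for the uncountable stages.

\begin{lemma}\label{lem:catch}
Assume $\pfrak=\dfrak=\kappa$, $\lambda<\kappa$ and $\CD(\lambda,\kappa)$. Let $B$ be a family of $\lambda$ pairwise almost disjoint subsets of $\omega$. Then there is $\mathcal G\subseteq B^\perp$ of size at most $\kappa$ such that every infinite $y\in B^\perp$ has an infinite intersection with some $G\in\mathcal G$.
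\end{lemma}

\begin{proof}
Enumerate $B$ injectively as $(a_\gamma)_{\gamma<\lambda}$, and choose distinct $x_\gamma\in2^\omega$. By Lemma~\ref{lem:cover}, there is a cover $\mathcal C$ of $2^\omega$ by at most $\kappa$ nonempty closed sets, each containing only finitely many $x_\gamma$. For $\alpha<\kappa$, let $\varphi_\alpha$ be given by Lemma~\ref{lem:local}(b) for the partition $(I^\alpha_j)_{j<\omega}$. For $\alpha,\beta<\kappa$ and $C\in\mathcal C$ put
\begin{align*}
G'(\alpha,\beta,C)&=\{m\in\dom\varphi_\alpha:(\exists n)\ m<f_\beta(n)\text{ and }\dist(\varphi_\alpha(m),C)\le2^{-n}\},\\
G(\alpha,\beta,C)&=G'(\alpha,\beta,C)\setminus\bigcup\{a_\gamma:x_\gamma\in C\}.
\end{align*}
Let $\mathcal G$ be the family of all sets $G(\alpha,\beta,C)$.

We first check that $G(\alpha,\beta,C)\perp a_\gamma$. This is clear if $x_\gamma\in C$. Otherwise $\dist(x_\gamma,C)>0$. Along $a_\gamma$ the points $\varphi_\alpha(m)$ tend to $x_\gamma$, while along $G'(\alpha,\beta,C)$ their distance from $C$ tends to $0$. So the two sets have a finite intersection.

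Now let $y\in B^\perp$ be infinite. By Fact~\ref{fact:scale} there is $\alpha$ such that $y\cap\dom\varphi_\alpha$ is infinite. By compactness there are $x\in2^\omega$ and $m_0<m_1<\cdots$ in this set with $\dist(\varphi_\alpha(m_n),x)\le2^{-n}$. Choose $C\in\mathcal C$ containing $x$, and $\beta$ such that $m_n<f_\beta(n)$ for almost all $n$. Then almost all $m_n$ belong to $G'(\alpha,\beta,C)$. Only finitely many sets $a_\gamma$ were removed from this set, and each of them is almost disjoint from $y$. Hence almost all $m_n$ belong to $G(\alpha,\beta,C)$.
\end{proof}

\section{Dealing with \texorpdfstring{$\afrak$}{a}}\label{sec:a}

Lemma~\ref{lem:catch} only gives an infinite intersection, and this intersection may be very sparse. The recursion needs more: a set that meets $y$ in almost all of the intervals we plan to use. We obtain such sets at stages of countable cofinality.

\begin{lemma}\label{lem:mad}
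Assume $\pfrak=\dfrak=\kappa$ and $\CD(\lambda,\kappa)$ for all $\lambda<\kappa$. Then there is a mad family of size at most $\kappa$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of ordinals below $\kappa$ of cofinality $\omega$. For each $\alpha\in\Lambda$ fix an increasing sequence $(\alpha_n)_{n<\omega}$ cofinal in $\alpha$. Also fix an injection $\Gamma:\Lambda\times\kappa\to\kappa$ with $\Gamma(\alpha,\beta)\ge\alpha$.

By recursion on $\xi<\kappa$ we define sets $a_\xi\subseteq\omega$, which may be finite. Write $A_\xi=\{a_\eta:\eta<\xi\}$. For $\alpha\in\Lambda$ and $\xi\ge\alpha$ we also define a set $R^\alpha_\xi\subseteq\omega$ of reserved indices. We maintain:
\begin{enumerate}[(R1)]
\item $a_\xi\perp a_\eta$ for $\eta<\xi$;
\item $R^\alpha_\xi$ is infinite, and $R^\alpha_\xi\subseteq^*R^\alpha_\eta$ for $\alpha\le\eta\le\xi$;
\item $a_\xi\cap I^\alpha_j=\emptyset$ for all $j\in R^\alpha_{\xi+1}$, whenever $\alpha\le\xi$.
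\end{enumerate}
Stage $\xi$ has three steps.
\smallskip

\noindent\textbf{Step 1: Catching $A_\xi^\perp$.} Apply Lemma~\ref{lem:catch} to $A_\xi$. List the resulting subfamily of $A_\xi^\perp$ as $(G^\xi_\zeta)_{\zeta<\kappa}$, with repetitions if necessary.
\smallskip

\noindent\textbf{Step 2: Limits.} If $\xi$ is a limit and $\alpha\in\Lambda\cap\xi$, let $R^\alpha_\xi$ be a pseudo-intersection of the sets $R^\alpha_\eta$ with $\alpha\le\eta<\xi$. It exists because $\xi<\pfrak$.

If $\xi=\alpha\in\Lambda$, apply Lemma~\ref{lem:local}(a) to the partition $(I^\alpha_j)_{j<\omega}$ and the families
\[
\mathcal B_n=A_{\alpha_n},\qquad
\mathcal G_n=\{G^\delta_\zeta:\alpha_n\le\delta<\alpha,\ \zeta<\alpha\}.
\]
These have size ${<}\kappa$, and $\mathcal G_n\subseteq\mathcal B_n^\perp$. Call the resulting sets $N_\alpha$ and $H^\alpha_n$. Put $R^\alpha_\alpha=N_\alpha$, and for $\beta<\kappa$ define
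\[
E^\alpha_\beta=\Bigl\{m\in\bigcup_{j\in N_\alpha}I^\alpha_j:\ m\in H^\alpha_n\text{ for every $n$ with }f_\beta(n)\le m\Bigr\}.
\]
Then
\begin{equation}\label{eq:Eperp}
E^\alpha_\beta\in A_\alpha^\perp.
\end{equation}
Indeed, any $a\in A_\alpha$ lies in some $A_{\alpha_n}$. The set $E^\alpha_\beta$ is almost contained in $H^\alpha_n\cap\bigcup_{j\in N_\alpha}I^\alpha_j$, which is almost disjoint from $a$.
\smallskip

\noindent\textbf{Step 3: The set $a_\xi$.} The sets $a_\xi$ for $\xi<\omega$ form a fixed partition of $\omega$ into infinite sets. If $\xi\ge\omega$ is not in the range of $\Gamma$, put $a_\xi=\emptyset$.

Suppose that $\xi=\Gamma(\alpha,\beta)$. For each $\gamma\in\Lambda$ with $\gamma\le\xi$, let $g_\gamma(n)$ be the least $k$ such that $[n,k)$ contains an interval $I^\gamma_j$ with $j\in R^\gamma_\xi$. Since $\xi<\bfrak$, a single function $g$ eventually dominates all these $g_\gamma$. Choose $j_0<j_1<\cdots$ in $R^\alpha_\xi$ such that
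\[
\min I^\alpha_{j_{k+1}}\ge g(\max I^\alpha_{j_k}+1)\quad\text{for all }k,
\]
and put
\begin{equation}\label{eq:axi}
a_\xi=E^\alpha_\beta\cap\bigcup_{k<\omega}I^\alpha_{j_k}.
\end{equation}
In all cases, for $\gamma\in\Lambda$ with $\gamma\le\xi$, let
\[
R^\gamma_{\xi+1}=\{j\in R^\gamma_\xi:I^\gamma_j\cap a_\xi=\emptyset\}.
\]

We check the requirements. Only the case $\xi=\Gamma(\alpha,\beta)$ needs an argument. (R3) holds by definition. For each $\gamma$, almost every gap between two successive intervals $I^\alpha_{j_k}$ contains some $I^\gamma_j$ with $j\in R^\gamma_\xi$. So $R^\gamma_{\xi+1}$ is infinite, which gives (R2).

For (R1), let $\eta<\xi$. If $\eta<\alpha$, use~\eqref{eq:Eperp}. If $\alpha\le\eta$, then almost all $j_k$ belong to $R^\alpha_{\eta+1}$ by (R2). So by (R3), the set $a_\eta$ meets only finitely many of the intervals in~\eqref{eq:axi}. This completes the recursion.
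\smallskip

\noindent\textbf{Maximality.} The infinite sets among the $a_\xi$ form an infinite almost disjoint family. Suppose that $y$ is infinite and $y\perp a_\xi$ for all $\xi<\kappa$.

For each $\delta<\kappa$, Step 1 gives $\zeta(\delta)<\kappa$ such that $y\cap G^\delta_{\zeta(\delta)}$ is infinite. By Fact~\ref{fact:scale}, there is $F(\delta)<\kappa$ above $\delta$ and $\zeta(\delta)$ such that, for every $\alpha\ge F(\delta)$, this set meets almost all intervals $I^\alpha_j$. Put $\delta_0=0$, $\delta_{k+1}=F(\delta_k)$ and $\alpha=\sup_k\delta_k$. Then $\alpha\in\Lambda$.

Given $n$, choose $k$ with $\delta_k\ge\alpha_n$, and let $G=G^{\delta_k}_{\zeta(\delta_k)}$. Then $G$ belongs to each of the families $\mathcal G_0,\dots,\mathcal G_n$ used at stage $\alpha$. Also $\alpha\ge F(\delta_k)$. Therefore, for almost all $j\in N_\alpha$,
\[
\emptyset\ne y\cap G\cap I^\alpha_j\subseteq H^\alpha_0\cap\dots\cap H^\alpha_n.
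\]
So we can choose $l_0<l_1<\cdots$, and points $m_j\in y\cap I^\alpha_j$ for $j\in N_\alpha\setminus l_0$, such that
\[
m_j\in H^\alpha_n\quad\text{whenever }j\ge l_n.
\]
Choose $\beta$ and $n^*$ such that $f_\beta(n)\ge\min I^\alpha_{l_n}$ for all $n\ge n^*$.

We claim that $m_j\in E^\alpha_\beta$ for every $j\in N_\alpha$ with $j\ge l_{n^*}$. For $n<n^*$ we have $j\ge l_n$, so $m_j\in H^\alpha_n$. For $n\ge n^*$, the inequality $f_\beta(n)\le m_j$ implies $j\ge l_n$, and again $m_j\in H^\alpha_n$. This proves the claim.

Finally, let $\xi=\Gamma(\alpha,\beta)$. Almost all of the indices $j_k$ in~\eqref{eq:axi} belong to $R^\alpha_\alpha=N_\alpha$. Hence $m_{j_k}\in y\cap a_\xi$ for almost all $k$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:zfc}
Assume $\pfrak=\dfrak=\kappa$. Then the following are equivalent:
\begin{enumerate}[(a)]
\item $\afrak=\kappa$.
\item $\CD(\kappa,\kappa)$.
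\item $\CD(\lambda,\kappa)$ for all $\lambda<\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:madcd} shows that (a) implies (b), and (b) clearly implies (c). By Lemma~\ref{lem:mad} and $\kappa=\bfrak\le\afrak$, (c) implies (a).
\end{proof}

For $\kappa=\aleph_1$, condition (c) is trivially true, so we recover the theorem of~\cite{PG}.

\section{Dealing with the failure of \texorpdfstring{$\CD$}{CD}}\label{sec:lower}

In this section, assume that $\lambda<\kappa$ are infinite cardinals and that $\CD(\lambda,\kappa)$ fails. Let $\chi$ be a sufficiently large regular cardinal. For every $M\preceq H(\chi)$ of size $\kappa$ with $\lambda+1\subseteq M$, Lemma~\ref{lem:cd}(b) gives a nonprincipal ultrafilter $U$ on $\lambda$ such that all functions $\lambda\to\omega$ in $M$ are $U$-constant. Call such a pair $(M,U)$ \emph{suitable}.

\begin{lemma}\label{lem:ulam}
Let $(M,U)$ be suitable. Let $\rho$ be the least ordinal such that some $f:\lambda\to\rho$ in $M$ is not $U$-constant. Then $\rho\le\lambda$, and $\rho$ is weakly inaccessible.
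\end{lemma}

\begin{proof}
The identity function shows that $\rho\le\lambda$. In particular $\rho+1\subseteq M$. Composing $f$ with a bijection $\rho\to|\rho|$ from $M$ shows that $\rho$ is a cardinal, and it is uncountable by suitability. For $\alpha<\rho$, the function $\min(f,\alpha)$ is in $M$ and hence $U$-constant. As $f$ is not $U$-constant,
\begin{equation}\label{eq:unb}
\{\gamma:f(\gamma)>\alpha\}\in U\quad\text{for all }\alpha<\rho.
\end{equation}

Suppose that $\rho$ is singular. Take a cofinal sequence $(\rho_i)_{i<\sigma}\in M$ with $\sigma<\rho$. The function $\gamma\mapsto\min\{i:f(\gamma)\le\rho_i\}$ is $U$-constant, which contradicts~\eqref{eq:unb}.

Suppose that $\rho=\sigma^+$. Take in $M$ a sequence of injections $e_\beta:\beta\to\sigma$ $(\beta<\rho)$. For $\alpha<\rho$, consider the function $\gamma\mapsto e_{f(\gamma)}(\alpha)$, with value $0$ where $f(\gamma)\le\alpha$. It belongs to $M$, so it has a constant value $i_\alpha<\sigma$ on a set in $U$. There are $\alpha<\alpha'<\rho$ with $i_\alpha=i_{\alpha'}$. By~\eqref{eq:unb}, some $\gamma$ satisfies $f(\gamma)>\alpha'$ and $e_{f(\gamma)}(\alpha)=e_{f(\gamma)}(\alpha')$. This contradicts injectivity.
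\end{proof}

We use the following results of Dodd and Jensen~\cite{DJ1,DJ2}; see also~\cite[Ch.~35]{Jech}.

\begin{fact}\label{fact:K}
Assume that there is no inner model with a measurable cardinal. Then the core model $K$ is an inner model of $\mathrm{ZFC}+\mathrm{GCH}$ such that:
\begin{enumerate}[(a)]
\item every set $X$ of ordinals is contained in some $Y\in K$ with $|Y|\le|X|+\aleph_1$;
\item there is no nontrivial elementary embedding of $K$ into a transitive class.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:K}
There is an inner model with a measurable cardinal.
\end{lemma}

\begin{proof}
Suppose not. Cardinals are computed in $V$ unless stated otherwise. By Lemma~\ref{lem:ulam} we have $\lambda>\omega_2$. As $K$ satisfies GCH, it contains at most $\lambda^+\le\kappa$ functions from $\lambda$ to $\omega_2$. Choose a suitable pair $(M,U)$ such that $M$ contains all of them. By Lemma~\ref{lem:ulam}, they are all $U$-constant.

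We show that any countably many sets $Z_n\in U\cap K$ have a nonempty intersection. By Fact~\ref{fact:K}(a), they all belong to some $\mathcal Z\in K$ with $\mathcal Z\subseteq\mathcal P(\lambda)$ and $|\mathcal Z|\le\aleph_1$. By GCH in $K$, there is in $K$ an injection of $\mathcal P(\mathcal Z)^K$ into $\omega_2$. So the function
\[
\gamma\mapsto\{Z\in\mathcal Z:\gamma\in Z\},
\]
which lies in $K$, is constant on some $Y\in U$. Each $Z_n$ meets $Y$ and therefore contains $Y$.

It follows that the ultrapower of $K$ by $U\cap K$, formed with functions from $K$, is well-founded. Let $j$ be the ultrapower embedding into its transitive collapse. Since $U$ is nonprincipal, the identity function represents an ordinal below $j(\lambda)$ that is not in the range of $j$. So $j$ is nontrivial, contradicting Fact~\ref{fact:K}(b).
\end{proof}

\section{Ultrapowers, forcing \texorpdfstring{$\pfrak=\dfrak<\afrak$}{p=d<a}}\label{sec:upper}

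Fix a measurable cardinal $\lambda$ and a regular $\kappa>\lambda$. We build a chain of $\kappa^+$ iterations, each of length $\kappa$. They all share the same $\kappa$ Hechler reals, and this keeps $\dfrak$ small.

We write $P\lessdot P'$ if $P$ is a complete subposet of $P'$, and $\Hech$ for Hechler forcing. If $Q$ lies in a model $W$, then $Q\lessdot_WQ'$ means that $Q$ is a suborder of $Q'$ and every maximal antichain of $Q$ in $W$ is a maximal antichain of $Q'$. The following facts are standard; see~\cite{JS,BF}.

\begin{fact}\label{fact:matrix}
\begin{enumerate}[(a)]
\item If $P\lessdot P'$ and $P'$ forces $\dot Q\lessdot_{V^P}\dot Q'$, then $P*\dot Q\lessdot P'*\dot Q'$.
\item If $W\subseteq W'$ are transitive models of ZFC, then $\Hech^W\lessdot_W\Hech^{W'}$.
\item If two finite support iterations satisfy $P_\beta\lessdot P'_\beta$ for all $\beta$ below a limit ordinal $\alpha$, then $P_\alpha\lessdot P'_\alpha$.
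\end{enumerate}
\end{fact}

To keep unions of chains ccc, we record why conditions are compatible.

\begin{definition}
A \emph{marking} of a poset $Q$ assigns to each $q\in Q$ a finite partial function $s(q)$ from the ordinals to $\omega$, in such a way that $q$ and $q'$ are compatible whenever $s(q)\cup s(q')$ is a function.
\end{definition}

A marked poset is ccc in every extension, by the $\Delta$-system lemma. Every $\sigma$-centered poset has a marking. A finite support product of marked posets is marked by taking the disjoint union of the marks of the nontrivial entries. We rename conditions, and arguments of marks, as ordinals whenever this is needed.

\begin{definition}
A \emph{frame} is a finite support iteration $\mathbf P=(P_\alpha)_{\alpha\le\kappa}$ with
\[
P_{\alpha+1}=P_\alpha*\dot Q_\alpha*\dot\Hech,
\]
together with names for markings of the posets $\dot Q_\alpha$, whose elements are forced to be ordinals. A frame $\mathbf P'$ \emph{extends} $\mathbf P$ if, for each $\alpha<\kappa$, the poset $P'_\alpha$ forces
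\begin{equation}\label{eq:ext}
\dot Q_\alpha\lessdot_{V^{P_\alpha}}\dot Q'_\alpha,\text{ and the two markings agree on }\dot Q_\alpha.
\end{equation}
\end{definition}

This is to be read recursively. By Fact~\ref{fact:matrix}, condition~\eqref{eq:ext} below $\alpha$ gives $P_\alpha\lessdot P'_\alpha$, so the condition at $\alpha$ makes sense. Extension is transitive. The Hechler real $d_\alpha$ added at step $\alpha$ is the same real for a frame and for its extensions.

\begin{lemma}\label{lem:frames}
\begin{enumerate}[(a)]
\item Every increasing chain of frames has a common extension.
\item Every frame $\mathbf P$ has an extension that adds a pseudo-intersection for each family in $V^{P_\kappa}$ of fewer than $\kappa$ subsets of $\omega$ whose finite intersections are infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(\mathbf P^\zeta)_\zeta$ be the chain. By recursion on $\alpha$, let $\dot Q'_\alpha$ be a $P'_\alpha$-name for $\bigcup_\zeta\dot Q^\zeta_\alpha$, with the union of the markings. Any two conditions lie in a common member of the chain, so this is a marking. A maximal antichain of $Q^\zeta_\alpha$ from $V^{P^\zeta_\alpha}$ is a maximal antichain of every later $Q^{\zeta'}_\alpha$, and hence of the union.

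(b) For each family in $V^{P_\alpha}$ whose finite intersections are infinite, take the usual $\sigma$-centered poset that adds a pseudo-intersection. Let $\dot R_\alpha$ name the finite support product of all these posets. Put $\dot Q'_\alpha=\dot Q_\alpha\times\dot R_\alpha$, identifying $q$ with $(q,1)$. Then~\eqref{eq:ext} holds. As $\kappa$ is regular and $P_\kappa$ is ccc, every family of fewer than $\kappa$ reals in $V^{P_\kappa}$ appears in some $V^{P_\alpha}$.
\end{proof}

\begin{lemma}\label{lem:ult}
Every frame $\mathbf P$ has an extension in which no almost disjoint family from $V^{P_\kappa}$ of size at least $\lambda$ is maximal.
\end{lemma}

\begin{proof}
Let $j:V\to M$ be the ultrapower embedding of a normal measure on $\lambda$. Write $(P^*_\iota)_{\iota\le j(\kappa)}$ for $j(\mathbf P)$, and $\dot Q^*_\iota$ for its marked iterands. The model $M$ is closed under countable sequences. So $j(\mathbf P)$ is, also in $V$, a finite support iteration of marked posets and Hechler forcings. Antichains of $P_\kappa$ are countable, so $j$ maps them pointwise. Hence $j{\restriction}P_\kappa$ is a complete embedding into $P^*_{j(\kappa)}$. Under this embedding, a name $\dot x$ for a real or an ordinal is related to $j(\dot x)$ as follows: a real keeps its value, and an ordinal $q$ is replaced by $j(q)$.

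For $\alpha\le\kappa$ put $\alpha^-=\sup\{j(\beta)+1:\beta<\alpha\}$. This sequence is continuous, $\alpha^-\le j(\alpha)$, and $(\alpha+1)^-=j(\alpha)+1$ for $\alpha<\kappa$. Since $\kappa>\lambda$ is regular, $\kappa^-=j(\kappa)$. Supports are finite, so $j$ embeds $P_\alpha$ completely into $P^*_{\alpha^-}$.

We regroup $j(\mathbf P)$ into a frame $\mathbf P'$ such that $P'_\alpha$ is equivalent to $P^*_{\alpha^-}$, with $j{\restriction}P_\alpha$ corresponding to the inclusion of $P_\alpha$. Work in an extension by $P^*_{\alpha^-}$, and consider the remainder of the iteration up to $P^*_{j(\alpha)}*\dot Q^*_{j(\alpha)}$. Call a condition $r$ of the remainder \emph{decided} if the mark of each nontrivial entry is decided by the part of $r$ preceding it. The decided conditions are dense. Let $Q'_\alpha$ be the set of decided conditions, each marked by the disjoint union of the marks of its entries. Two conditions with compatible marks have a common extension, constructed coordinate by coordinate. So $Q'_\alpha$ is marked. Following it by Hechler forcing brings us to $P^*_{(\alpha+1)^-}$.

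Identify $q\in Q_\alpha$ with the condition whose only entry is $j(q)$, in the iterand $Q^*_{j(\alpha)}$. Membership in $Q_\alpha$, the order and the marks are decided by conditions $p$ in the $P_\alpha$-generic filter, and each such $j(p)$ lies in the $P^*_{\alpha^-}$-generic filter. So by elementarity the identification preserves the order. It also preserves the marks, once the argument $j(x)$ at coordinate $j(\alpha)$ is renamed as $x$.

If $(\dot q_n)_{n<\omega}$ is forced to enumerate a maximal antichain of $\dot Q_\alpha$, then $(j(\dot q_n))_{n<\omega}$ is forced to enumerate a maximal antichain of $\dot Q^*_{j(\alpha)}$. The corresponding conditions then form a maximal antichain of $Q'_\alpha$. This proves~\eqref{eq:ext}.

Finally, suppose that $p\in P_\kappa$ forces the sets $\dot a_i$ $(i<\mu)$ to be infinite and pairwise almost disjoint, where $\mu\ge\lambda$. Let $\dot b$ be the term with index $\lambda$ of the sequence $j((\dot a_i)_{i<\mu})$. The ordinal $\lambda$ is not in the range of $j$. So $j(p)$ forces that $\dot b$ is infinite and almost disjoint from $j(\dot a_i)$ for each $i<\mu$. As $j(\dot a_i)$ names the same set as $\dot a_i$, the family is no longer maximal.
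\end{proof}

\begin{lemma}\label{lem:force}
There is a ccc poset forcing $\pfrak=\dfrak=\kappa<\afrak$.
\end{lemma}

\begin{proof}
Build an increasing chain of frames $(\mathbf P^\zeta)_{\zeta<\kappa^+}$, starting from any frame. At limits use Lemma~\ref{lem:frames}(a). At successors apply Lemma~\ref{lem:frames}(b) and then Lemma~\ref{lem:ult}. Let $P=\bigcup_{\zeta<\kappa^+}P^\zeta_\kappa$. Each $P^\zeta_\kappa$ is a complete subposet of $P$. Any $\aleph_1$ conditions lie in a single $P^\zeta_\kappa$, so $P$ is ccc. Consequently, every sequence of at most $\kappa$ reals in $V^P$ belongs to some $V^{P^\zeta_\kappa}$.

Every real lies in some $V^{P^\zeta_\alpha}$ with $\alpha<\kappa$, and is then dominated by $d_\alpha$. Hence $\dfrak\le\kappa$. The uses of Lemma~\ref{lem:frames}(b) give $\pfrak\ge\kappa$. So $\pfrak=\dfrak=\kappa\le\afrak$. By the uses of Lemma~\ref{lem:ult}, there is no mad family of size $\kappa$.
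\end{proof}

Putting the sections together, we obtain the main result.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item If $\pfrak=\dfrak<\afrak$, then there is a weakly inaccessible cardinal below $\dfrak$, and there is an inner model with a measurable cardinal.
\item If $\kappa$ is a regular cardinal above a measurable cardinal, then some ccc poset forces $\pfrak=\dfrak=\kappa<\afrak$.
\end{enumerate}
In particular, $\mathrm{ZFC}+(\pfrak=\dfrak<\afrak)$ is equiconsistent with $\mathrm{ZFC}+{}$``there is a measurable cardinal''.
\end{theorem}

\begin{proof}
For (a), let $\kappa=\dfrak$. By Theorem~\ref{thm:zfc}, $\CD(\lambda,\kappa)$ fails for some $\lambda<\kappa$, and $\lambda$ is necessarily uncountable. Now apply Lemmas~\ref{lem:ulam} and~\ref{lem:K}. Item (b) is Lemma~\ref{lem:force}.
\end{proof}

\begin{corollary}
Assume $\dfrak<\afrak$ and that there is no weakly inaccessible cardinal below $\dfrak$. Then $\pfrak<\dfrak$. In particular, every model of $\dfrak=\aleph_2<\afrak$ satisfies $\pfrak=\aleph_1$.
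\end{corollary}

\section{Extensions}\label{sec:ext}

\subsection{The independence number}

Let $\ifrak$ be the least size of a maximal independent family on $\omega$. Vaughan~\cite{Va} asked whether $\ifrak<\afrak$ is consistent, and by~\cite{PG} this fails if $\ifrak=\aleph_1$. The latter result extends to all cardinals, and here no exception for large cardinals is needed.

\begin{theorem}
If $\pfrak=\ifrak$, then $\afrak=\ifrak$.
\end{theorem}

\begin{proof}
By Shelah's inequality $\dfrak\le\ifrak$ (see~\cite{Blass}), we have $\pfrak=\dfrak=\ifrak$. So by Theorem~\ref{thm:zfc} it is enough to prove $\CD(\ifrak,\ifrak)$.

Let $\mathcal I$ be a maximal independent family of size $\ifrak$. Let $B$ range over the finite intersections of members of $\mathcal I$ and complements of other members. For $x\in\mathcal I$ define a point $z_x$ with the following coordinates:
\begin{itemize}
\item for $m\in\omega$, $z_x(m)$ is $1$ if $m\in x$, and $0$ otherwise;
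\item for $n\in\omega$ and $\varepsilon\in\{0,1\}$, $z_x(B,n,\varepsilon)$ is the least $m\in B\setminus n$ with $z_x(m)=\varepsilon$, or $0$ if there is none.
\end{itemize}
These are $\ifrak$ distinct points in a product of $\ifrak$ copies of $\omega$.

Suppose that $z$ is an accumulation point, and let $x^*=\{m:z(m)=1\}$. Given $(B,n,\varepsilon)$, let $m=z(B,n,\varepsilon)$. Choose $x\in\mathcal I$, not used in forming $B$, such that $z_x$ agrees with $z$ at $(B,n,\varepsilon)$ and at $m$. By independence, $m\in B\setminus n$ and $z(m)=\varepsilon$. Thus $x^*$ splits every $B$. So $x^*\notin\mathcal I$ and $\mathcal I\cup\{x^*\}$ is independent, a contradiction.
\end{proof}

\subsection{Other hypotheses}

The equality $\pfrak=\dfrak$ in Theorem~\ref{thm:main}(a) cannot be weakened to $\bfrak=\dfrak\le\pfrak^+$, as Shelah's model of $\bfrak=\dfrak=\aleph_2<\afrak$ shows. We do not decide whether $\hfrak=\dfrak<\afrak$ has large cardinal strength. Nor do we determine how small $\dfrak$ can be in a model of $\pfrak=\dfrak<\afrak$. Theorem~\ref{thm:main} leaves open, for instance, whether it can be the successor of the least weakly inaccessible cardinal.

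\end{document}
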